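\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\sW}{\mathcal W}
\newcommand{\sC}{\mathcal C}
\newcommand{\sZ}{\mathcal Z}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\title[Divisibility in Suslin homology]{Divisibility in Suslin homology over $p$-adic fields and its applications}
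\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Zero-cycles, Suslin homology, Albanese kernel, local fields}
\subjclass[2020]{Primary 14C25; Secondary 14G20, 19E15}

\begin{document}

\begin{abstract}
For a smooth quasi-projective variety of any dimension over a $p$-adic field, we show that the Albanese kernel in Suslin homology is the direct sum of a divisible group and a group of finite exponent. No assumption is made on the reduction. The second summand is finite for surfaces and in the semistable case. We give applications to Somekawa $K$-groups, to Galois descent and to zero-cycles with modulus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a smooth variety which is not proper, the role of the Chow group of zero-cycles is taken by Suslin homology. Over a $p$-adic field, this group contains as special cases the Chow groups of projective varieties, the Milnor $K$-groups of the field and the class groups of geometric class field theory. This paper determines its structure up to a group of finite exponent.

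Let $k$ be a finite extension of $\Q_p$ and let $U$ be a smooth geometrically connected quasi-projective variety over $k$. The group $H_0^S(U)$ is the group of zero-cycles on $U$ modulo divisors of functions on normalized curves which take the value $1$ at every point at infinity \cite[Theorem~5.1]{Sch}. We write $F^1(U)$ for its degree zero part and put
\[
F^2(U)=\Ker\bigl(\alb_U\colon F^1(U)\to \Alb_U(k)\bigr),
\]
where the semi-abelian variety $\Alb_U$ is Serre's generalized Albanese variety. The $p$-adic Lie group $\Alb_U(k)$ is well understood, so the problem is to describe $F^2(U)$.

Suppose first that $U$ is projective. A conjecture of Colliot-Th\'el\`ene \cite{CT95}, in the form given in \cite[Conjecture~3.5.4]{RS}, says that $F^2(U)$ is the direct sum of a finite group and a divisible group. The prime to $p$ part is a theorem of Saito and Sato \cite{SS} (see also \cite{CT11}). The published results on the $p$-part concern special varieties, notably products of curves with restricted reduction type \cite{RS}, \cite{GL} and surfaces dominated by them \cite{GaR}.

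Now let $U$ be open. Finiteness results of Saito--Sato type beyond the smooth projective case were obtained in \cite{BK}. Gazaki and Rathore conjectured that $F^2(U)$ has the same structure for every smooth quasi-projective surface, and reduced this to the projective conjecture \cite[Conjecture~1.4, Theorem~1.5]{GaR}. Our aim is to treat open varieties of every dimension, including the $p$-part.

Call an abelian group \emph{almost divisible} if it is the direct sum of a divisible group and a group of finite exponent. The main results are the following.

\begin{thm}\label{thm:A}
Let $U$ be a smooth geometrically connected quasi-projective variety over a finite extension $k$ of $\Q_p$. Then $F^2(U)$ is almost divisible and $\Coker(\alb_U)$ is finite.
\end{thm}

\begin{thm}\label{thm:B}
In the setting of Theorem~\ref{thm:A}, write $U=X\setminus D$ with $X$ smooth projective and $D$ a simple normal crossing divisor. Then $F^2(U)$ is the direct sum of a divisible group and a finite group in each of the following cases.
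\begin{enumerate}
\item $\dim U\le 2$.
\item $X$ and each irreducible component of $D$ have strictly semistable reduction.
\end{enumerate}
\end{thm}

Case (1) is the conjecture of Gazaki and Rathore. In case (2), the various models need not be compatible with one another. We do not prove that the summand of finite exponent is finite for every $U$. In particular, the full conjecture of Colliot-Th\'el\`ene is not settled here.

\subsection{Applications}
Theorem~\ref{thm:A} for a product of semi-abelian varieties gives the structure of their Somekawa $K$-group, whatever the reduction types.

\begin{cor}\label{cor:Som}
Let $G_1,\dots,G_r$ be semi-abelian varieties over $k$, with $r\ge2$. Then $K(k;G_1,\dots,G_r)$ is almost divisible.
\end{cor}

The second application is a finiteness statement which holds for every $U$.

\begin{cor}\label{cor:Gal}
For $U$ as in Theorem~\ref{thm:A}, the map $F^2(U)\to F^2(U_{\bar k})^{G_k}$ is surjective, and $H_0^S(U)\to H_0^S(U_{\bar k})^{G_k}$ has finite cokernel.
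\end{cor}

The theorem also extends to Chow groups with modulus (Corollary~\ref{cor:mod}).

\subsection{Idea of the proofs}
Almost divisibility descends along alterations. For projective $X$ we may therefore assume that there is a semistable model, and we need two facts.

The first is that $\CH_0(X)$ is generated by points of bounded degree (Section~\ref{sec:bdd}). An unramified point of degree $n$ lies on a curve of genus $O(n)$, whose Picard group is generated by points of degree $O(\log n)$. This way of lowering the degree is Deligne's, from his finiteness theorem for $\ell$-adic sheaves \cite{EK}.

The second is that every homomorphism $\CH_0(X)\to\Z_p$ kills $F^2(X)$ (Section~\ref{sec:char}). Along each curve, such a homomorphism is an abelian integral. We show that it is analytic near a rational point and that its differential is a global $1$-form.

We pass to open varieties by the Gysin sequence and compare its boundary term with the torus of $\Alb_U$, as is done for surfaces in \cite{GaR}. In higher dimension the boundary term is no longer covered by the class field theory of curves. We control it in Section~\ref{sec:SK} by writing $SK_1(Z)/n$ as a quotient of $\CH_0(Z\times E)$ for a Tate curve $E$.

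\subsection{Notations}
Throughout, $k$ is a finite extension of $\Q_p$ with ring of integers $\sO$, uniformizer $\pi$, residue field $\F=\F_q$ and absolute Galois group $G_k$. A closed point of a $k$-variety is \emph{unramified} if its residue field is unramified over $k$. A connected smooth projective variety has \emph{strictly semistable reduction} if it has a projective strictly semistable model over the ring of integers of its field of constants. The kernel and cokernel of multiplication by $n$ on an abelian group $A$ are $A[n]$ and $A/n$.

We use the following without further mention. If $G$ is a semi-abelian variety over $k$, then $G(k)$ has finite torsion and $G(k)/n$ is finite for all $n\ge 1$. If $G$ is an abelian variety, the logarithm identifies $G(k)$ modulo torsion with a $\Z_p$-lattice in the Lie algebra \cite{Mat}.

\section{Preliminaries}

Part (2) of the first lemma is essentially \cite[Lemma~3.1]{GaR}.

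\begin{lem}\label{lem:ad}
\begin{enumerate}
\item An abelian group $A$ is almost divisible if and only if some $N\ge1$ kills $A/n$ for all $n\geq 1$. In this case $NA$ is divisible and $A\cong NA\oplus A/N$.
\item Quotients and extensions of almost divisible groups are almost divisible.
\item If a composite $A\to B\to A$ is multiplication by a positive integer and $B$ is almost divisible, then so is $A$.
\item Let $A\subset B$ with $B$ almost divisible. If $B/A$ is finite or torsion-free, then $A$ is almost divisible.
\end{enumerate}
\end{lem}
\begin{proof}
If $N$ kills every $A/n$, then $NA\subset nNA$ for all $n$. So $NA$ is divisible, hence a direct summand. The converse is clear. Parts (2) and (3) follow from (1), because $A\mapsto A/n$ is a right exact functor. In (4), the finite case follows from (3), and in the torsion-free case $A/n$ injects into $B/n$.
\end{proof}

We shall also use the Bertini theorem of Altman and Kleiman \cite[Theorem~7]{AK} in the following form.

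\begin{lem}\label{lem:AK}
Let $X$ be a smooth projective geometrically connected $k$-variety of positive dimension. Any finite subscheme of $X$ whose tangent spaces have dimension at most one lies on a smooth projective geometrically connected curve in $X$.
\end{lem}

\section{Closed points of bounded degree}\label{sec:bdd}

A finite flat morphism $\sW\to\PP^e_{\sO}$ will be called a \emph{good projection} if it is \'etale at the generic points of the special fibre of $\sW$. We first construct such morphisms. The shape of the formula below is borrowed from \cite{Ked}.

\begin{lem}\label{lem:proj}
Let $\sW$ be a connected regular projective flat $\sO$-scheme whose special fibre $W$ is reduced of dimension $e\ge1$. Let $\sZ\subset\sW$ be a closed subscheme which is finite over $\sO$, and let $t_1,\dots,t_e$ be functions on $\sZ$. Then there is a good projection $\sW\to\PP^e_{\sO}$ whose restriction to $\sZ$ is $(1:t_1:\dots:t_e)$.
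\end{lem}
\begin{proof}
On each component of $W$, pick a closed point outside $\sZ$ at which $W$ is smooth. Add its first infinitesimal neighbourhood in $W$ to $\sZ$, and let the $t_i$ be \'etale coordinates there. Any morphism with the prescribed restriction is now generically \'etale on $W$.

Fix a projective embedding. By prime avoidance, there is a form $u_0$ which vanishes at no point of $\sZ$ and at no generic point of $W$. Then $W\cap V(u_0)$ has dimension $e-1$ and misses $\sZ$. So we can successively choose forms $u_1,\dots,u_e$ vanishing on $\sZ$ such that $u_0,\dots,u_e$ have no common zero on $W$, and hence none on $\sW$.

Passing to powers, we give all the $u_i$ the same large degree. There are then forms $v_i$ of that degree with $v_i=t_iu_0$ on $\sZ$. The forms
\[
(u_0^2:u_1^2+u_0v_1:\dots:u_e^2+u_0v_e)
\]
have no common zero. They define a finite morphism with the required restriction. It is flat because its source and target are regular of the same dimension.
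\end{proof}

We say that a good projection $h\colon\sC\to\PP^1_{\sO}$ has \emph{size at most} $a$, where $a\geq 1$, if $(h_*\sO_{\sC})(a)$ is globally generated. The scheme $\sC$ is allowed to be singular.

\begin{lem}\label{lem:curve}
Let $f\colon\sW\to\PP^e_{\sO}$ be a good projection. There is a constant $c_f$ with the following property. Let $P\in\sO[T]$ be monic of degree $n$ with irreducible reduction, and let $y\in\A^e(\sO[T]/P)$. Then $y$ extends to a morphism $\phi\colon\PP^1_{\sO}\to\PP^e_{\sO}$ such that the base change of $f$ along $\phi$ is a good projection of size at most $c_fn$.
\end{lem}
\begin{proof}
Fix $m_0\geq 1$ such that $(f_*\sO_{\sW})(m_0)$ is globally generated. Fix also a point $b\in\A^e(\F_{q^{n_0}})$ outside the branch locus of $f$. Choose a monic $Q\in\sO[T]$ with irreducible reduction, whose degree is $n_0$ or $2n_0$ and is different from $n$.

By the Chinese remainder theorem, there are polynomials $\phi_1,\dots,\phi_e$ of degree less than $\deg PQ$ which give $y$ modulo $P$ and $b$ modulo $(\pi,Q)$. Add $PQ$ to $\phi_1$, so that it becomes monic of degree $\deg PQ$. We obtain a morphism $\phi$ of degree at most $n+2n_0$ whose special fibre is not contained in the branch locus. The base change has size at most $m_0(n+2n_0)$.
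\end{proof}

\begin{lem}\label{lem:pic}
Let $h\colon\sC\to\PP^1_{\sO}$ be a good projection of degree $\delta$ and size at most $a$. Let $m$ be an integer with $2^{m/2}>8\delta^2a$. Then $\Pic(\sC)$ is generated by effective Cartier divisors which are finite \'etale over $\sO$ of degree at most $\delta(m+1)$.
\end{lem}
\begin{proof}
The special fibre $C_0$ is Cohen--Macaulay and generically reduced, hence reduced. We have $h_*\sO_{C_0}=\bigoplus_{i=1}^\delta\sO(-a_i)$ with $a_i\le a$. Therefore $h^1(\sO_{C_0})\le\delta a$, and the discriminant divisor $S\subset\PP^1_{\F}$ has degree $2\sum a_i\le2\delta a$. Call a closed point of $C_0\setminus h^{-1}(S)$ \emph{small} if its degree is at most $\delta(m+1)$.

We first show that the small points generate $\Pic(C_0)$. Let $E$ be a component of the normalization of $C_0$, with genus $g$ and constant field $\F_{q'}$. Let $\mathfrak m$ be the pull-back of $S$ to $E$. Then
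\[
[\F_{q'}:\F]\le\delta,\qquad 2g+\deg\mathfrak m\le B:=4\delta^2a.
\]
The discriminant lies in the conductor of the normalization. So the ray class group of $(E,\mathfrak m)$ maps to $\Pic(C_0)$. As $E$ varies, the images generate $\Pic(C_0)$, because every line bundle is represented by a divisor disjoint from $h^{-1}(S)$.

The ray class group is finitely generated. It is thus enough to show that a character $\psi$ of finite order which kills the small points is trivial. For $j\in\{m,m+1\}$, let $N_j$ be the number of $\F_{q'^j}$-points of $E$ outside $\mathfrak m$. By the Weil bound,
\[
N_j\ge q'^j-Bq'^{j/2}>Bq'^{j/2}.
\]
All these points lie over small points, so the character sum of $\psi$ over $\F_{q'^j}$ equals $N_j$. If $\psi$ were nontrivial on classes of degree zero, Weil's theorem would bound this sum by $Bq'^{j/2}$. Hence $\psi=\zeta^{\deg}$ for a root of unity $\zeta$. Since $N_m$ and $N_{m+1}$ are positive, $\zeta^m=\zeta^{m+1}=1$. So $\psi$ is trivial.

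The scheme $\sC$ is smooth over $\sO$ at a small point. By Hensel's lemma, the point lifts to a Cartier divisor which is finite \'etale over $\sO$. It remains to treat a line bundle $L$ on $\sC$ which is trivial on $C_0$.

Let $\Sigma$ be the sum of the closed points of $\A^1_{\F}\setminus S$ of degree dividing $m$. Then $\deg\Sigma\ge q^m-2\delta a\ge a$. So $D_0=h^*\Sigma$ is a sum of distinct small points and $H^1(C_0,\sO(D_0))=0$. Lift $D_0$ to an \'etale divisor $D_1$. By the vanishing of $H^1$, the canonical section of $\sO(D_0)$ lifts to a section of $L(D_1)$. Its zero scheme $D_2$ is a relative effective Cartier divisor with special fibre $D_0$. Thus $L\cong\sO(D_2-D_1)$, and the connected components of $D_1$ and $D_2$ are of the required kind.
\end{proof}

\begin{prop}\label{prop:bdd}
Let $\sX$ be a connected regular projective flat $\sO$-scheme with reduced special fibre and generic fibre $X$. Then $\CH_0(X)$ is generated by unramified closed points of bounded degree.
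\end{prop}
\begin{proof}
We may assume that $d=\dim X\ge1$. We first show that the unramified points generate. Let $x$ be a closed point with residue field $L$, and write $\sO_L=\sO[\tau]$. The pair $(x,\tau)$ embeds $\gamma=\Spec\sO_L$ in $\sW=\sX\times\PP^1_{\sO}$. Both schemes are regular. So if $I$ is the ideal of $\gamma$, the $\sO_L$-module $I/I^2$ has a basis $t_1,\dots,t_{d+1}$.

Apply Lemma~\ref{lem:proj} with $\sZ=V(I^2)$ to get a good projection $f\colon\sW\to\PP^{d+1}_{\sO}$. By Nakayama's lemma, $\gamma$ is a connected component of the preimage of the zero section of $\A^{d+1}_{\sO}$. Lemma~\ref{lem:curve} with $P=T$ and $y=0$ gives $h\colon\sC\to\PP^1_{\sO}$ such that $\gamma$ is a connected component of $h^{-1}(0)$. In particular, $\gamma$ is a Cartier divisor on $\sC$. Apply Lemma~\ref{lem:pic} and push forward along the proper map $\sC_k\to X$. This writes $[x]$ as a combination of unramified points.

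We now bound the degree. Let $Y$ be the smooth locus of the special fibre of $\sX$. By Lemma~\ref{lem:proj} and quasi-compactness, there are finitely many good projections $\sX\to\PP^d_{\sO}$ such that each point of $Y$ has a neighbourhood on which one of them is an \'etale map to $\A^d_{\sO}$.

Let $x$ be unramified of degree $n$, and write $\sO_L=\sO[T]/P$. The resulting $\sO_L$-point of $\sX$ specializes into $Y$, because $\sX\otimes\sO_L$ is regular. Choose one of our projections $f$ which is suitable at this point of $Y$, and apply Lemma~\ref{lem:curve} with $y=f(x)$. The point $x$ gives a section of $h^{-1}(V(P))\to V(P)$ along which this map is \'etale. Its image is open and closed in $h^{-1}(V(P))$, so it is a Cartier divisor on $\sC$.

By Lemma~\ref{lem:pic}, the class $[x]$ is a combination of unramified points of degree at most $c(1+\log n)$, where $c$ depends only on the finite set of projections. This bound is less than $n$ for large $n$. Induction on $n$ finishes the proof.
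\end{proof}

\section{Homomorphisms to $\Z_p$}\label{sec:char}

Until Section~\ref{sec:proj}, $X$ is a smooth projective geometrically connected $k$-variety of dimension $d\ge1$ with a point $x\in X(k)$.

\subsection{Analytic coordinates}
By Bertini's theorem, we can choose forms $\ell_0,\dots,\ell_d$ of the same degree with two properties. The functions $u_j=\ell_j/\ell_0$ are local parameters at $x$, with $\ell_0(x)\neq0$. Any $d-1$ of $\ell_1,\dots,\ell_d$ cut out a smooth curve.

Fix $i$. The curves $C_{i,b}=\{\ell_j=b_j\ell_0\text{ for }j\ne 0,i\}$ form a smooth projective family with geometrically connected fibres for $b$ near $0\in\A^{d-1}$. Let $J_{i,b}$ be their Jacobians, and trivialize their Lie algebras near $b=0$.

After rescaling analytic coordinates, the group law of $J_{i,b}$ near zero is a formal group law whose coefficients are restricted power series in $b$ over $\sO$. Its logarithm and exponential converge on a ball independent of $b$. So there is a fixed lattice $\Lambda_i$ such that, for all small $b$, the logarithm identifies an open subgroup of $J_{i,b}(k)$ with $\Lambda_i$, analytically in all variables.

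Identify a neighbourhood of $x$ in $X(k)$ with a ball in $k^d$ by $u=(u_1,\dots,u_d)$. Let $u^{(i)}$ be the point obtained from $u$ by replacing $u_i$ with $0$. The points $u$ and $u^{(i)}$ lie on the same curve $C_{i,b}$, and $J_{i,b}(k)=\Pic^0(C_{i,b})$. For small $u$ we obtain an analytic function
\begin{equation}\label{eq:lambda}
\lambda_i(u)=\log\bigl([u]-[u^{(i)}]\bigr)\in\Lambda_i,\qquad\lambda_i(0)=0.
\end{equation}
This gives the following well-known fact.

\begin{lem}\label{lem:lc}
For every $n\ge1$, the map $X(k)\to\CH_0(X)/n$ is locally constant.
\end{lem}
\begin{proof}
If $u$ is small enough, then $\lambda_i(u)\in n\Lambda_i$ for all $i$, so $[u]-[u^{(i)}]$ is divisible by $n$. Setting the coordinates to zero one at a time, we get $[u]\equiv[x]$ modulo $n$.
\end{proof}

Now let $\chi\colon\CH_0(X)\to\Z_p$ be any homomorphism. By a \emph{curve through $x$} we mean a morphism $(C,c)\to(X,x)$, where $C$ is a smooth projective connected curve and $c\in C(k)$. Every additive map between finite free $\Z_p$-modules is $\Z_p$-linear. Hence there is a unique $\omega_C\in H^0(C,\Omega^1_C)$ such that
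\begin{equation}\label{eq:omega}
\chi(z)=\Tr_{k/\Q_p}\langle\omega_C,\log z\rangle\qquad\text{for all }z\in\Pic^0(C).
\end{equation}

\begin{lem}\label{lem:formal}
There is $F\in\widehat{\sO}_{X,x}$ such that, for every curve through $x$, the pull-back of $dF$ is the formal expansion of $\omega_C$ at $c$.
\end{lem}
\begin{proof}
Put $f(u)=\chi([u]-[x])$. We first show that $f$ is $\Q_p$-analytic near $0$, by the method of Mahler coefficients (cf.\ \cite{Am}). Let $s=d[k:\Q_p]$ and choose $\Z_p$-linear coordinates $y=(y_1,\dots,y_s)\in\Z_p^s$ on a small ball, each depending on only one $u_i$. The coordinates of $\lambda_i$ in a $\Z_p$-basis of $\Lambda_i$ are power series in $y$. By shrinking the ball, we arrange that their coefficients of total degree $j$ lie in $p^{2sj}\Z_p$.

By \eqref{eq:lambda}, the difference $f(u)-f(u^{(i)})$ is the value at $\lambda_i(u)$ of a linear form $\Lambda_i\to\Z_p$ which does not depend on $u_i$. So if all variables but $y_\alpha$ are fixed, $f$ is a power series in $y_\alpha$ whose $j$-th coefficient lies in $p^{2sj}\Z_p$. Let $\Delta_\alpha$ be the forward difference operator in $y_\alpha$. Then $\Delta_\alpha^jf$ takes values in $p^{2sj}\Z_p$. For a multi-index $J=(j_1,\dots,j_s)$, this gives
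\[
\Delta^Jf(0)\in p^{2s\max j_\alpha}\Z_p\subset p^{2|J|}\Z_p.
\]
Since $v_p(J!)\le|J|$, the series $\sum_J\Delta^Jf(0)\binom yJ$ converges to a restricted power series. It agrees with $f$ at points whose coordinates are nonnegative integers. Both functions are continuous in each variable separately, so they agree on $\Z_p^s$.

Let $\sigma$ run over the $\Q_p$-embeddings of $k$ in $\bar k$. The functions $\sigma(u_i)$ are obtained from the $y_\alpha$ by an invertible linear substitution over $\bar k$. So $f(u)=\Phi((\sigma u)_\sigma)$ for a convergent power series $\Phi$ without constant term.

Take a curve through $x$ with a local parameter $t$ at $c$. Let $u(t)$ be the expansion of $u$ along it, and put $I(t)=\int_0^t\omega_C$. By \eqref{eq:omega},
\[
\Phi\bigl((u^\sigma(\sigma t))_\sigma\bigr)=\sum_\sigma I^\sigma(\sigma t)
\]
for small $t\in k$, where a superscript indicates the action on coefficients. This is therefore an identity of power series in the independent variables $\sigma t$. Set those with $\sigma\ne\mathrm{id}$ equal to zero. We get $F(u(t))=I(t)$, where $F\in\bar k[[u]]$ is obtained from $\Phi$ in the same way. The series $F$ does not depend on the curve. Applying a $k$-linear projection $\bar k\to k$ to its coefficients, we may take $F\in k[[u]]$.
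\end{proof}

\subsection{Algebraicity}

\begin{lem}\label{lem:alg}
The form $dF$ is the expansion of some $\eta\in H^0(X,\Omega_X^1)$.
\end{lem}
\begin{proof}
Let $u_1,\dots,u_d\in\sO_{X,x}$ now be any system of local parameters. Put $\partial_i=\partial/\partial u_i$ and $\theta=\sum u_i\partial_i$. We claim that $\theta F$ is a rational function.

Choose a countable subfield $k_0\subset k$ over which $X$, $x$, the $u_i$ and $F$ are defined. Put $v_1=1$ and choose $v_2,\dots,v_d\in k$ algebraically independent over $k_0$. Let $k_1=k_0(v_2,\dots,v_d)$. The substitution $u=tv$ embeds $k_0[[u]]$ in $k_1[[t]]$. It identifies $k_0(X)$ with a finite extension of $k_1(t)$ inside $k_1((t))$. So $k_0(X)$ is the function field of a smooth projective curve $C_1$ over $k_1$, with a rational point at which $t$ is a local parameter.

The base change $C=C_1\otimes_{k_1}k$ is a curve through $x$, along which $u=tv$. By Lemma~\ref{lem:formal},
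\[
(\theta F)(tv)\,\frac{dt}{t}=d\bigl(F(tv)\bigr)\in H^0(C_1,\Omega^1_{C_1/k_1})\otimes_{k_1}k.
\]
The left side has coefficients in $k_1$. Applying a $k_1$-linear projection $k\to k_1$, we see that it lies in $H^0(C_1,\Omega^1_{C_1/k_1})$. Hence $\theta F\in k_0(X)$, as claimed.

Replace one parameter $u_i$ with $u_i+u_i^2$. The operator $\theta'$ of this new system satisfies
\[
\theta-\theta'=\frac{u_i^2}{1+2u_i}\,\partial_i.
\]
The claim applies to both systems, so $\partial_iF$ is rational. Thus $\eta=dF$ is a rational $1$-form, regular at $x$.

Suppose that $\eta$ has a pole along a prime divisor. At a general closed point $y$ of that divisor, write $\eta=g^{-m}\eta_0$, where $m\ge1$, the function $g$ is a local equation, and $\eta_0$ is regular with $\eta_0(y)\ne0$. Choose a tangent vector at $y$ on which neither $dg$ nor $\eta_0$ vanishes. By Lemma~\ref{lem:AK}, some smooth curve $C\subset X$ contains $x$ and passes through $y$ in that direction. Then $\eta|_C$ has a pole at $y$. This contradicts $\eta|_C=\omega_C$.
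\end{proof}

\begin{prop}\label{prop:char}
Every homomorphism $\chi\colon\CH_0(X)\to\Z_p$ vanishes on $F^2(X)$.
\end{prop}
\begin{proof}
The form $\eta$ of Lemma~\ref{lem:alg} comes from an invariant form on $\Alb_X$. Given a zero-cycle $z$ of degree zero, choose a smooth curve $C$ containing $x$ and the support of $z$. Since $\omega_C=\eta|_C$, formula \eqref{eq:omega} and the functoriality of the logarithm give
\[
\chi(z)=\Tr_{k/\Q_p}\langle\eta,\log\alb_X(z)\rangle.\qedhere
\]
\end{proof}

\subsection{The projective case}\label{sec:proj}
We use two known results. By de Jong \cite[Theorem~6.5]{dJ}, a geometrically integral projective $k$-variety admits an alteration by a smooth projective variety which is geometrically connected with strictly semistable reduction over a finite extension of $k$. By Saito and Sato \cite[Theorem~0.3]{SS}, if $X$ has strictly semistable reduction, then $F^1(X)$ is the direct sum of a finite group and a group divisible by all integers prime to $p$.

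\begin{prop}\label{prop:proj}
Let $X$ be a smooth projective geometrically connected $k$-variety.
\begin{enumerate}
\item If $X$ has strictly semistable reduction, then $\CH_0(X)/n$ is finite for all $n\ge1$.
\item In general, $F^2(X)$ is almost divisible.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition~\ref{prop:bdd}, the group in (1) is generated by the images of $X(L)$ for finitely many finite extensions $L/k$. Each $X(L)$ is compact, so its image is finite by Lemma~\ref{lem:lc} for $X_L$. This proves (1).

For (2), take an alteration $X'\to X$ as above. Pull-back and push-forward are given by correspondences, so they preserve Albanese kernels. Their composite is multiplication by the degree. By Lemma~\ref{lem:ad}(3), we may assume that $X$ has strictly semistable reduction. After a further unramified extension, it also has a rational point.

The group $I=F^1(X)/F^2(X)$ has finite torsion, and we have exact sequences
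\[
I[n]\to F^2(X)/n\to F^1(X)/n.
\]
By the theorem of Saito and Sato, $F^2(X)/n$ has bounded order for $n$ prime to $p$. By (1), $F^2(X)/p$ is finite. Hence $M=\varprojlim F^2(X)/p^j$ is a finitely generated $\Z_p$-module, and it surjects onto each $F^2(X)/p^j$. By Lemma~\ref{lem:ad}(1), it suffices to prove that $M$ is finite.

Otherwise there is a nonzero homomorphism $\chi\colon F^2(X)\to\Z_p$. The group $\operatorname{Ext}^1_{\Z}(A,\Z_p)$ vanishes for torsion-free $A$, so $\operatorname{Ext}^1_{\Z}(I,\Z_p)$ is finite. A nonzero multiple of $\chi$ therefore extends to $F^1(X)$, and then to $\CH_0(X)=F^1(X)\oplus\Z$. This contradicts Proposition~\ref{prop:char}.
\end{proof}

\section{Zero-cycles with coefficients in Milnor $K$-theory}\label{sec:SK}

For a smooth quasi-projective $k$-scheme $W$ and $r\ge0$, put
\[
C_r(W)=\Hom\bigl(\Z,M(W)(r)[r]\bigr)
\]
in Voevodsky's category of motives over $k$. We recall the standard properties of these groups (see \cite{Voe}, \cite{Yam}). We have $C_0(W)=H_0^S(W)$, and $C_r(W)$ is generated by the images of $K^M_r(k(w))$ for the closed points $w\in W$. If $W$ is projective of dimension $d$, then
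\[
C_r(W)=\CH^{d+r}(W,r)=\Coker\Bigl(\bigoplus_{\dim y=1}K^M_{r+1}(k(y))\to\bigoplus_{\dim w=0}K^M_r(k(w))\Bigr).
\]
In particular $C_1(W)=SK_1(W)$ in this case.

Let $Z\subset W$ be a smooth closed subscheme of codimension $c$. There is a Gysin triangle $M(W\setminus Z)\to M(W)\to M(Z)(c)[2c]$, and $\Hom(\Z,M(Z)(s)[s+j])=0$ for $j>0$. Hence $C_r(W)$ does not change if we remove a closed subset of codimension at least two. For $c=1$ we get an exact sequence
\begin{equation}\label{eq:gysin}
C_{r+1}(Z)\xrightarrow{\ \partial\ }C_r(W\setminus Z)\to C_r(W)\to0.
\end{equation}
It is functorial for morphisms transversal to $Z$ \cite{Deg}.

\begin{lem}\label{lem:C2}
The order of $C_2(W)/n$ is finite and bounded independently of $n$.
\end{lem}
\begin{proof}
We may take $W$ connected and replace $k$ with its field of constants. By the norm residue theorem, $K_3^M$ of a $p$-adic field is divisible. So $C_3$ is always divisible, and \eqref{eq:gysin} lets us replace $W$ with a smooth compactification.

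We show that the norm $C_2(W)/n\to K_2^M(k)/n$ is injective. By Lemma~\ref{lem:AK}, it is enough to treat a curve $W$. The norm residue theorem and the localization sequence then embed $C_2(W)/n$ in
\[
H^4_{\text{\'et}}(W,\mu_n^{\otimes3})\cong H^2(k,\mu_n^{\otimes2})\cong K_2^M(k)/n.
\]
By local duality, the last group has order $|\mu_n(k)|$, which is bounded.
\end{proof}

\begin{lem}\label{lem:tate}
If $Z$ is a smooth projective geometrically connected $k$-variety with strictly semistable reduction, then $SK_1(Z)/n$ is finite for all $n\ge1$.
\end{lem}
\begin{proof}
Let $E$ be the Tate curve $\G_m/\pi^{3n\Z}$. The $n$-th power map $\G_m/\pi^{3\Z}\to E$ is a $\mu_n$-torsor $\alpha$. For a finite extension $L/k$ and $a\in L^\times$, its fibre over the image of $a$ in $E(L)$ has class $a\in L^\times/n$.

Send a closed point $w$ of $Z\times E$ to the push-forward to $SK_1(Z)/n$ of $\alpha(w)\in k(w)^\times/n$. By the previous remark, the resulting map on zero-cycles is surjective.

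This map respects rational equivalence. Indeed, let $\Gamma\to Z\times E$ be a normal proper curve and let $g\in k(\Gamma)^\times$. The generic fibre of $\alpha|_\Gamma$ is the Kummer class of a function $h$ whose divisor is divisible by $n$. We can choose $h$ to be a unit on the support of $\operatorname{div}(g)$. Up to sign, the image of $\operatorname{div}(g)$ is then the push-forward of the tame symbol of $\{h,g\}$, which is zero.

Thus $SK_1(Z)/n$ is a quotient of $\CH_0(Z\times E)/n$. The curve $E$ has strictly semistable reduction. So does $Z\times E$, since a product of strictly semistable models becomes strictly semistable after blow-ups in the special fibre \cite[Proposition~2.1]{Har}. Now apply Proposition~\ref{prop:proj}(1).
\end{proof}

\begin{prop}\label{prop:V}
Let $W$ be a smooth geometrically connected quasi-projective $k$-variety. Then $V(W)=\Ker(\Nm\colon C_1(W)\to k^\times)$ is almost divisible.
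\end{prop}
\begin{proof}
By \eqref{eq:gysin} and Lemma~\ref{lem:C2}, we may assume that $W$ is projective. Using an alteration and Lemma~\ref{lem:ad}(3), we may also assume that it has strictly semistable reduction. We use three known facts about smooth projective $W$.
\begin{enumerate}
\item[(a)] $V(W)=T\oplus D$ with $T$ torsion and $D$ divisible \cite[Proposition~2.3]{Sato}, \cite[Theorem~5.1]{GuR}.
\item[(b)] The kernel of the reciprocity map $SK_1(W)\to\pi_1^{\rm ab}(W)$ is the direct sum of a finite group and a group divisible by all integers prime to $p$ \cite{For}.
\item[(c)] $\pi_1^{\rm ab}(W)$ has finite torsion \cite{Yos}.
\end{enumerate}
The kernel in (b) lies in $V(W)$ by local class field theory. It has finite index there by (a) and (c). Hence $V(W)/n$ has bounded order for $n$ prime to $p$.

Since $k^\times[p]$ is finite, Lemma~\ref{lem:tate} shows that $V(W)/p=T/p$ is finite. Choose a finite subgroup of $T$ which surjects onto $T/p$. It then surjects onto $T/p^j=V(W)/p^j$ for every $j$. We conclude by Lemma~\ref{lem:ad}(1).
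\end{proof}

\section{Structure of Suslin homology}

Write $U=X\setminus D$, where $X$ is smooth projective of dimension $d$ and $D=D_1+\dots+D_m$ has simple normal crossings. Let $D_i^\circ$ be the complement in $D_i$ of the other components. Removing the singular locus of $D$ does not change $C_0(X)$, so \eqref{eq:gysin} gives an exact sequence
\begin{equation}\label{eq:main}
\bigoplus_{i=1}^mC_1(D_i^\circ)\xrightarrow{\ \partial\ }H_0^S(U)\to\CH_0(X)\to0.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:A}}
Both assertions can be checked over a finite extension of $k$. This follows by restriction and norm, using Lemma~\ref{lem:ad}(3) and the finiteness of $\Alb_U(k)/n$. We therefore assume that every $D_i^\circ$ is geometrically connected and has a rational point. For $d\le1$, the theorem follows from the theory of generalized Jacobians, so let $d\ge2$.

Let $\Xi\subset\Z^m$ be the group of divisors $\sum n_iD_i$ which are algebraically equivalent to zero on $X_{\bar k}$. By \cite{Ser}, $\Alb_U$ is an extension of $\Alb_X$ by the torus $\mathbb T$ with character group $\Xi$. Consider the maps
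\[
\bigoplus_iC_1(D_i^\circ)\xrightarrow{\ \Nm\ }(k^\times)^m\xrightarrow{\ \rho\ }\mathbb T(k)=\Hom(\Xi,k^\times),
\]
where $\rho$ is restriction to $\Xi$. The first map is surjective, and its kernel is almost divisible by Proposition~\ref{prop:V}. The second has finite cokernel, and its kernel is $\Hom(\Z^m/\Xi,k^\times)$.

Let $C\subset X$ be a smooth projective curve which meets $D$ transversally at smooth points of $D$. The sequence \eqref{eq:main} for $C\cap U$ is, up to sign, the usual sequence
\[
\bigoplus_{y\in C\cap D}k(y)^\times\to\Pic(C,C\cap D)\to\Pic(C)\to0,
\]
and it maps to the sequence for $U$. We draw two consequences.

First, $\alb_U\circ\,\partial=\pm\rho\circ\Nm$. Indeed, on tori, the map from the generalized Jacobian of $C\cap U$ to $\Alb_U$ is dual to the pull-back of divisors. This proves the formula on $k(y)^\times$ for $y\in C\cap D$. By Bertini's theorem, every closed point of $D_i^\circ$ occurs for some $C$.

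Second, $\partial$ kills the diagonal image of $k^\times$ in $\bigoplus_yk(y)^\times$. So $\Nm(\Ker\partial)$ contains $(a^{C\cdot D_i})_i$ for all $a\in k^\times$.

We claim that the vectors $(C\cdot D_i)_i$ span a subgroup of finite index in $\Hom(\Z^m/\Xi,\Z)$. Take a very ample $H$ such that every $H+D_j$ is very ample. Among our curves are general complete intersections of classes $H^{d-1}$ and $(H+D_j)H^{d-2}$. A divisor $B=\sum n_iD_i$ which has degree zero on all of these satisfies $BH^{d-1}=B^2H^{d-2}=0$. By the Hodge index theorem it is numerically trivial, so a positive multiple of it lies in $\Xi$. This proves the claim.

Since $k^\times/n$ and $k^\times[n]$ are finite, it follows that $\Nm(\Ker\partial)$ has finite index in $\Ker\rho$. Let $G$ be the image of $\partial$. Then
\[
G\cap F^2(U)=\partial\bigl(\Nm^{-1}(\Ker\rho)\bigr)
\]
contains $\partial(\Ker\Nm)$ with finite index. It is therefore almost divisible.

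The snake lemma gives an exact sequence
\[
0\to G\cap F^2(U)\to F^2(U)\to F^2(X)\to\Coker\rho.
\]
As $\Coker\rho$ is finite, Proposition~\ref{prop:proj}(2) and Lemma~\ref{lem:ad} show that $F^2(U)$ is almost divisible.

Finally, the Jacobian of a smooth complete intersection curve surjects onto $\Alb_X$. So the image of $\alb_X$ is open in the compact group $\Alb_X(k)$. Together with the finiteness of $\Coker\rho$, this shows that $\Coker(\alb_U)$ is finite.\qed

\subsection{Proof of Theorem~\ref{thm:B}}
By Theorem~\ref{thm:A} and Lemma~\ref{lem:ad}(1), we must show that $F^2(U)/n$ is finite for all $n$. The group $H_0^S(U)/F^2(U)$ has finite torsion, so it suffices to show that $H_0^S(U)/n$ is finite. By \eqref{eq:main}, \eqref{eq:gysin} and Lemma~\ref{lem:C2}, this follows if $\CH_0(X)/n$ and all the $SK_1(D_i)/n$ are finite.

In case (2), these groups are finite by Proposition~\ref{prop:proj}(1) and Lemma~\ref{lem:tate}.

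In case (1), we may assume that $d=2$, since $F^2(U)=0$ for $d\le1$. For a smooth projective curve over a $p$-adic field, the kernel of the norm on $SK_1$ is the direct sum of a finite group and a divisible group \cite{Sai}. So $SK_1(D_i)/n$ is finite. For a smooth projective surface over $k$, the group $\CH_0(X)[n]$ is finite for every $n$ \cite[Th\'eor\`eme~8.1]{CT93}. Hence the summand of finite exponent in $F^2(X)$ is finite, and so is $\CH_0(X)/n$.\qed

\section{Applications}

\subsection{Proof of Corollary~\ref{cor:Som}}
Kahn and Yamazaki \cite{KY} identify $K(k;G_1,\dots,G_r)$ with $\Hom(\Z,G_1\otimes\dots\otimes G_r)$ in the category of effective motivic complexes. Put $G=\prod G_i$. The tensor product of the canonical maps $M(G_i)\to G_i$ gives a homomorphism
\[
H_0^S(G)\to K(k;G_1,\dots,G_r).
\]
The target is generated by symbols $\{a_1,\dots,a_r\}_{L/k}$ with $L/k$ finite and $a_i\in G_i(L)$. Such a symbol is the image of the norm from $L$ to $k$ of the cycle
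\[
([a_1]-[0])\times\dots\times([a_r]-[0]).
\]
We have $\Alb_G=G$, and this cycle has degree zero and sum zero because $r\ge2$. So the Somekawa group is a quotient of $F^2(G)$, and Theorem~\ref{thm:A} applies.\qed

\subsection{Proof of Corollary~\ref{cor:Gal}}
By \cite{SpSz}, the generalized Albanese map over $\bar k$ is injective on torsion. So $F^2(U_{\bar k})$ is torsion-free. Let $z$ be a Galois invariant element of this group. By taking a norm, we see that a positive multiple of $z$ comes from $F^2(U)$. By Theorem~\ref{thm:A}, a further multiple $nz$ comes from the maximal divisible subgroup of $F^2(U)$. Thus $nz=nw$ with $w$ in the image of $F^2(U)$, and hence $z=w$. The second assertion follows because $\alb_U$ and the degree map have finite cokernels.\qed

\subsection{Zero-cycles with modulus}
Let $\mathfrak D$ be an effective divisor on $X$ with support $X\setminus U$. The group $\CH_0(X|\mathfrak D)$ is the group of zero-cycles on $U$ modulo divisors of functions on normalized curves which are congruent to $1$ modulo the pull-back of $\mathfrak D$. The Albanese variety with modulus is an extension of $\Alb_U$ by a vector group, and we state the result for any such extension.

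\begin{cor}\label{cor:mod}
Let $A$ be a commutative extension of $\Alb_U$ by a vector group $V$. Let $\alpha\colon\CH_0(X|\mathfrak D)^{\deg=0}\to A(k)$ be a homomorphism lifting $\alb_U$. Then $\Ker\alpha$ is almost divisible.
\end{cor}
\begin{proof}
Let $K$ be the kernel of $\CH_0(X|\mathfrak D)\to H_0^S(U)$. It is generated by images of groups $(1+\mathfrak m_y)/(1+\mathfrak m_y^j)$, where $y$ is a closed point of a smooth curve. These groups are divisible in characteristic zero, so $K$ is divisible.

Since $\alpha(K)\subset V(k)$ is torsion-free, $K\cap\Ker\alpha$ is divisible. The image of $\Ker\alpha$ in $F^2(U)$ is the kernel of a homomorphism $F^2(U)\to V(k)/\alpha(K)$, whose target is a $\Q$-vector space. The corollary now follows from Theorem~\ref{thm:A} and parts (2) and (4) of Lemma~\ref{lem:ad}.
\end{proof}

\end{document}
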